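\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{0,1\}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\List}{List}
\DeclareMathOperator{\est}{est}
\DeclareMathOperator{\negs}{neg}

\title{Strong ETH Holds for Sherali-Adams and Nullstellensatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $\eps>0$ there are unsatisfiable $k$-CNF formulas on
$n$ variables, with $k=\mathrm{poly}(1/\eps)$, that require Sherali-Adams
refutations of degree $(1-\eps)n$ and size $2^{(1-\eps)n}$. The coefficients
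are unrestricted, the same bounds hold for Nullstellensatz over every field,
and both bounds are optimal up to~$\eps$. If twin variables are added to
Sherali-Adams, the size bound persists for coefficients of magnitude
$2^{o(n)}$, and for arbitrary coefficients we obtain $(3/2)^{(1-\eps)n}$.
The proof builds a signed measure from a truncated character sum. We use
probabilistic polynomials to turn the truncation error, which is initially only
small, into an error that no polynomial of degree $(1-\eps)n$ can detect.
\end{abstract}

\section{Introduction}

An unsatisfiable $k$-CNF formula on $n$ variables can be refuted by inspecting
all $2^n$ assignments. The strong exponential time hypothesis (Strong ETH) of
Impagliazzo and Paturi~\cite{IP01} asserts that, as $k$ grows, no algorithm
improves on the base~$2$. The same question can be asked of a proof system. One
says that \emph{Strong ETH holds} for the system if for every $\eps>0$ there
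are a constant $k$ and unsatisfiable $k$-CNF formulas that require refutations
of size $2^{(1-\eps)n}$. Such a statement is unconditional, and it applies to
every algorithm that reasons within the system.

The answer depends on the system. Algorithms for $k$-SAT with running time
$2^{o(n)}$ have recently been announced, and Uezato and Sonoda~\cite{US26}
build on them to give $\mathsf{TC}^0$-Frege refutations of size $2^{o(n)}$ for
all unsatisfiable $k$-CNF formulas. Many weaker systems are known to require
size $2^{\Omega(n)}$, but the constant in the exponent has been determined for
very few of them.

Pudl\'ak and Impagliazzo~\cite{PI00} proved that Strong ETH holds for tree-like
resolution. Beck and Impagliazzo~\cite{BI13} extended this to regular
resolution, and for general resolution they proved the lower bounds $(1-\eps)n$
on width and $(3/2)^{(1-\eps)n}$ on size. Bonacina and
Talebanfard~\cite{BT16,BT17} improved the dependence of $\eps$ on $k$ and
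allowed a small amount of irregularity. More recently, Efremenko and
Itsykson~\cite{EI25} established Strong ETH for depth-$n$ resolution over
parities.

All of these results concern variants of resolution. For
Nullstellensatz~\cite{BIKPP96} and Sherali-Adams~\cite{SA90}, the basic
algebraic and semi-algebraic systems, parity constraints give degree
$\Omega(n)$~\cite{Gri01,Sch08} and size $2^{\Omega(n)}$ (see~\cite{AH19}).
This method stops at degree about $n/2$, because a random sum of parity
constraints contains each variable with probability at most $1/2$. Beck and
Impagliazzo overcome this obstacle in resolution by using equations modulo a
large prime, encoding each residue as a sum of bits. It suffices for them that
a few unassigned bits can produce every residue. Sherali-Adams, however, is
sensitive to the fact that the residues are not produced with exactly the same
probability. To our knowledge, neither degree $(1-\eps)n$ nor size
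$2^{(1-\eps)n}$ was known for $k$-CNF formulas in either system.

\subsection{Our Result}

We show that exhaustive search is essentially optimal for both systems.

\begin{theorem}[Informal]\label{thm:informal}
For every $\eps>0$ there are unsatisfiable $k$-CNF formulas on $n$ variables,
with $k=\mathrm{poly}(1/\eps)$, that require degree $(1-\eps)n$ and size
$2^{(1-\eps)n}$ in Sherali-Adams. The same holds for Nullstellensatz over any
field.
\end{theorem}

In particular, the Sherali-Adams hierarchy of linear programs needs almost all
of its $n$ levels to solve $k$-SAT. Since Sherali-Adams degree is at most
resolution width up to an additive constant~\cite{DMR09}, this strengthens the
width bound of~\cite{BI13}, with a worse polynomial dependence of $k$ on
$1/\eps$.

Sherali-Adams is also studied with \emph{twin variables}, which make every
conjunction of literals a single monomial. This extension is called SAR
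in~\cite{ALN16}, and we prove two bounds for it. First, the coefficients of any
refutation sum to at least $2^{(1-\eps)n}$. Hence Strong ETH holds for SAR with
coefficients bounded by $2^{o(n)}$, and also for unary Sherali-Adams,
SubCubeSums and MaxSAT resolution. Second, with arbitrary coefficients, SAR
requires size $(3/2)^{(1-\eps)n}$. We do not reach base $2$ when twin variables
and arbitrary coefficients are both allowed. That would imply Strong ETH for
general resolution, which remains open.

\subsection{Organization}

Section~\ref{sec:prelim} defines the proof systems. Section~\ref{sec:overview}
reduces the main theorem to the construction of a pseudo-measure and outlines
this construction. Section~\ref{sec:samples} develops tools for a single block
of variables, and Section~\ref{sec:systems} defines the formula and the
properties we require of it. Sections~\ref{sec:measure} and~\ref{sec:positive}
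construct and analyze the pseudo-measure, and Section~\ref{sec:ns} treats
Nullstellensatz. In Section~\ref{sec:random} we verify that a random formula
has the required properties. Section~\ref{sec:conclusion} lists open problems.

\section{Preliminaries}\label{sec:prelim}

We write $|v|$ for the number of non-zero entries of a vector $v$, and $\E$ for
expectation over a uniformly random Boolean assignment. Polynomials are
identified with the functions they compute on the Boolean cube. The parity
function is $\chi(y)=(-1)^{|y|}$. We repeatedly use the following fact, valid
over any field:
\begin{equation}\label{eq:parity}
 \sum_{y\in\bits^m}\chi(y)P(y)=0\qquad\text{whenever }\deg P<m.
\end{equation}

A \emph{term} $T$ is a product of literals $x_j$ or $1-x_j$ on distinct
variables. We identify it with the partial assignment that makes it $1$. It has
$|T|$ literals, of which $\negs(T)$ are negative. For a clause $C$, let
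$\overline C$ be the term that falsifies $C$, and let $\ell_C$ be the sum of
the literals of $C$ minus~$1$.

A \emph{Sherali-Adams refutation} of a CNF formula $F$ is an identity
\begin{equation}\label{eq:refutation}
 \sum_j a_jT_jP_j=-1\qquad\text{on }\bits^n,
\end{equation}
where each $a_j$ is a positive real, each $T_j$ is a term, and each $P_j$ is
$1$, $\pm\overline C$ or $\ell_C$ for a clause $C$ of $F$. Thus both customary
encodings of clauses are available. In a \emph{Nullstellensatz refutation} over
a field $\F$, we instead have $a_j\in\F$, and each $P_j$ is of the form
$\overline C$. We use the following measures.
\begin{itemize}[nosep]
\item The \emph{degree} is $\max_j|T_j|$.
\item The \emph{size} is $\sum_j2^{\negs(T_j)}$, the total number of monomials
in the $T_j$.
\item The \emph{twin size} is the number of summands.
\item The \emph{coefficient size} of a Sherali-Adams refutation is
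$\sum_ja_j$.
\end{itemize}
The usual definitions (see~\cite{ALN16}) also charge for the $P_j$ and for the
Boolean axioms. For a $k$-CNF formula, the usual degree is at least ours minus
$k$ and the usual sizes are at least $2^{-k}$ times ours, so our lower bounds
apply to them as well. Conversely, assigning a falsified clause to each point
of the cube refutes any unsatisfiable formula with $m$ clauses in twin size and
coefficient size $2^n$. Expanding the multiplier of each clause gives size at
most $m2^n$.

A unary refutation has integer coefficients and derives a negative integer.
Dividing by its magnitude shows that unary size is at least the minimum
coefficient size. A SubCubeSums refutation~\cite{FMSV23} of size $s$ writes
$\sum_C\overline C-1$ as a sum of $s$ terms, which gives coefficient size
$m+s$. A MaxSAT resolution step preserves $\sum_C\overline C$ and creates
$O(n)$ clauses, so a refutation with $s$ steps gives coefficient size
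$O(m+ns)$.

\section{Main Theorem and Proof Overview}\label{sec:overview}

\begin{theorem}[Main theorem]\label{thm:main}
For every $0<\eps\le1/2$ there is a $k\le\eps^{-O(1)}$ such that the following
holds for every field $\F$ and all large $n$. There is an unsatisfiable $k$-CNF
formula on $n$ variables with $O_\eps(n)$ clauses for which every Sherali-Adams
refutation, and every Nullstellensatz refutation over $\F$, has
\begin{enumerate}[nosep]
\item degree at least $(1-\eps)n$,
\item size at least $2^{(1-\eps)n}$, and
\item twin size at least $(3/2)^{(1-\eps)n}$.
\end{enumerate}
Moreover, every Sherali-Adams refutation has coefficient size at least
$2^{(1-\eps)n}$.
\end{theorem}

Fix a small $\delta>0$ and divide the $n=bN$ variables into $N$ \emph{blocks}
of size $b$. We write an assignment as $x=(y_1,\dots,y_N)$ with
$y_i\in\bits^b$. A term $T$ is \emph{narrow} if $|T|\le(1-6\delta)n$. A block
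is \emph{open} in $T$ if $T$ leaves at least $\delta b$ of its variables
unassigned. A term is \emph{spread} if it is narrow and all blocks are open in
it.

Potechin and Zhang~\cite{PZ22} and de Rezende, Potechin and Risse~\cite{RPR24}
bound coefficient size by means of signed measures that approximately respect
the axioms. We use a version of the pseudo-measures of~\cite{RPR24} that makes
no error on narrow terms.

\begin{definition}[Pseudo-measure]
A function $\mu\colon\bits^n\to\mathbb R$ is a \emph{pseudo-measure} for $F$ if
\begin{enumerate}[label=(M\arabic*),nosep]
\item\label{M1} $\E[\mu T]=0$ for every narrow term $T$ that falsifies a clause
of $F$,
\item\label{M2} $\E[\mu T]\ge0$ for every narrow term $T$,
\item\label{M3} $\E[\mu T]\ge2^{-|T|-N-1}$ for every spread term $T$, and
\item\label{M4} $|\mu(x)|\le2^{\delta n}$ for all $x$.
\end{enumerate}
A \emph{design over $\F$ for a term $\rho$} is a linear functional, defined
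over an extension of $\F$, that is non-zero on $\rho$ and vanishes on every
narrow term that falsifies a clause of $F$.
\end{definition}

\begin{theorem}\label{thm:measure}
Let $1/\delta$ be a large enough integer. There are integers
$1/\delta\le b\le k\le\delta^{-O(1)}$ such that, for every field $\F$ and all
large $N$, some unsatisfiable $k$-CNF formula with $bN$ variables and
$O_\delta(N)$ clauses has a pseudo-measure and has a design over $\F$ for every
spread term.
\end{theorem}

\subsection{Pseudo-Measures Imply Strong Lower Bounds}

We derive the main theorem by two random restrictions. Setting variables to
zero to remove monomials is standard~\cite{IPS99}, and the passage from
near-maximal width to base $3/2$ follows~\cite{BI13}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider a refutation \eqref{eq:refutation} of the formula from
Theorem~\ref{thm:measure}. We claim that
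\begin{equation}\label{eq:wide}
 \text{for every spread $\rho$ there is a $j$ with $\rho T_j\ne0$ and
 $|\rho T_j|>(1-7\delta)n$.}
\end{equation}
Suppose not. Split each $\rho T_jP_j$ according to the values of the at most
$k\le\delta n$ variables of $P_j$. This expresses it as a combination of narrow
terms, where only terms that falsify a clause can have a negative coefficient.
By \ref{M1} and \ref{M2} we get $\E[\mu\rho T_jP_j]\ge0$ for all $j$, so
$\E[\mu\rho]\le0$, contradicting \ref{M3}. For Nullstellensatz, a design for
$\rho$ vanishes on every $\rho T_jP_j$ but not on $\rho$, again a
contradiction.

Taking $\rho=1$ gives degree greater than $(1-7\delta)n$. For coefficient size,
the summands with $|T_j|\le(1-7\delta)n$ satisfy $\E[\mu T_jP_j]\ge0$ as above.
Applying \ref{M4} and $|P_j|\le k$ to the others gives
\[
 2^{-N-1}\le\E[\mu]=-\sum_ja_j\E[\mu T_jP_j]
 \le k\,2^{-(1-8\delta)n}\sum_ja_j .
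\]

For size, sample $\rho$ by independently leaving each variable unassigned with
probability $1/2$ and setting it to $0$ otherwise. For twin size, let each
variable be unassigned, $0$ or $1$ with probability $1/3$ each. In both cases
Chebyshev's inequality shows that a block keeps at least $b/4$ unassigned
variables with probability at least $1/2$. Hence $\rho$ is spread with
probability at least $2^{-N}$.

Fix a term $T$ and a set $Y$ of variables not in $T$. Consider the event that
$\rho T\ne0$ and that $\rho T$ leaves exactly $Y$ unassigned. Its probability
is a product over the variables. In the first experiment, negative literals of
$T$ contribute $1$ and all other variables contribute $1/2$. In the second,
every variable contributes at most $2/3$. There are at most $2^{H(7\delta)n}$
sets $Y$ with $|Y|\le7\delta n$, where $H$ is the binary entropy function. So
\eqref{eq:wide} and a union bound give
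\[
 2^{-N}\le2^{H(7\delta)n}\sum_j2^{\negs(T_j)-n}
 \qquad\text{and}\qquad
 2^{-N}\le2^{H(7\delta)n}\sum_j(2/3)^n .
\]
Since $N\le\delta n$, all the bounds follow for a suitable
$\delta=\Theta(\eps^2)$. If $b$ does not divide $n$, add fewer than $b$ unused
variables. Setting them to $0$ in a refutation increases none of the measures.
\end{proof}

\subsection{The Truncation Error Should Be Invisible}

We now outline the proof of Theorem~\ref{thm:measure}. Let
$g=g(x)=(|y_1|,\dots,|y_N|)\bmod p$, and consider a sparse unsatisfiable system
$Ag=\alpha$ over $\F_p$. With $\omega=e^{2\pi\mathrm i/p}$, the natural
candidate for a pseudo-measure, in the spirit of~\cite{Gri01,Sch08}, is the
truncated sum
\begin{equation}\label{eq:naive}
 \sum_{|\lambda|\le2w}\omega^{\lambda\cdot(Ag-\alpha)} .
\end{equation}
At a point that violates an equation, all summands cancel except those on the
boundary of the truncation. A cancellation of this kind also underlies the
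analysis in~\cite{RPR24}. By expansion, a boundary summand has a non-trivial
factor $\omega^{a|y_i|}$ in almost every block. Its correlation with a narrow
term is therefore small. It is not zero, however, and a refutation with large
coefficients could exploit this. By \eqref{eq:parity}, the correlation would
vanish if each factor were $\chi(y_i)$ times a polynomial of low degree.

Every function of $|y|$ has this form on those $y$ whose weight is predicted
well by a fixed small sample of the coordinates. We take one sample for each
element of a second, much larger field $\F_q$, such that each $y$ is
mispredicted by only a short \emph{list} of samples. We then weaken each
equation. It may now also be satisfied by choosing values from the lists that
solve a second equation over $\F_q$, and it is waived if its own designated
sample is on one of the lists. The lists are short, so the formula stays
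unsatisfiable. The characters of the second system can be represented by
functions of exactly the desired form.

We combine the characters of the two systems with coefficients that obey
Pascal's rule. The resulting sum agrees with \eqref{eq:naive} on combinations
of few equations, while each summand on its boundary uses many equations of the
second system. This gives \ref{M1}.

\subsection{The Main Part Should Be Strictly Positive}

The new summands are small, but they may be negative where \eqref{eq:naive} is
close to zero. This happens on terms that violate an original equation and
satisfy its weakened version. We therefore sum over all small sets $E$ of
equations to be omitted, and weight each set by a non-negative polynomial of
low degree that vanishes unless all equations in $E$ are satisfied in one of
the new ways. Every narrow term then splits into pieces that either have
measure exactly zero or have a main part that dominates all errors.

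\section{Samples and Lists}\label{sec:samples}

We fix the following parameters for the rest of the paper:
\begin{gather*}
 t=\delta^{-3},\qquad p\in[t^4,2t^4]\text{ prime},\qquad
 h=p^3,\qquad r=h^7,\qquad b=h^8,\qquad k=tb,\\
 L=5h^3,\qquad q\in[8L^t,32L^t]\text{ prime},\qquad
 \Lambda=h^{6r},\qquad \eta=e^{-\delta b/p^2}.
\end{gather*}
By Bertrand's postulate there are at least two choices for $q$, and we pick one
different from the characteristic of $\F$. Note that $k\le\delta^{-O(1)}$.
Asymptotic notation involving these parameters refers to $\delta\to0$. We will
use that
\begin{equation}\label{eq:params}
 \ln q=O(t\ln p),\qquad t\ln p=o(\delta^2p),\qquad
 7rt\le\delta b/2,\qquad p\eta\le1/2 .
\end{equation}

Given \emph{samples} $S_v\subseteq[b]$ of size $r=b/h$, one for each
$v\in\F_q$, let $\est_v(y)$ be $h$ times the number of ones of $y$ in $S_v$.
The \emph{list} of $y\in\bits^b$ is
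\[
 \List(y)=\{0\}\cup
 \bigl\{v\in\F_q:\bigl||y|-\est_v(y)\bigr|>r\bigr\}.
\]
The argument behind the Johnson bound shows that all lists can be made short.

\begin{lemma}\label{lem:lists}
The samples can be chosen so that $|\List(y)|\le L$ for all $y\in\bits^b$.
\end{lemma}

\begin{proof}
Split $[b]$ into $r$ groups of size $h$, and let each $S_v$ independently pick
one random element from each group. For $u\ne v$, Hoeffding's inequality gives
$|S_u\cap S_v|\le r/h+r/(2h^3)$ except with probability $e^{-h/2}<q^{-2}$. Fix
samples for which this holds for all pairs.

Let $z_v$ be the vector equal to $1-h$ on $S_v$ and to $1$ elsewhere. Then
$\langle z_v,y\rangle=|y|-\est_v(y)$ and
$\langle z_u,z_v\rangle=h^2|S_u\cap S_v|-b$. The latter is at most $hb$ if
$u=v$ and at most $b/(2h^2)$ otherwise. Suppose that $\ell\ge1$ indices satisfy
$\langle z_v,y\rangle>r$. Summing over them and applying Cauchy--Schwarz,
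\[
 \ell^2r^2<b\bigl(\ell hb+\ell^2b/(2h^2)\bigr),
\]
so $\ell<2h^3$. The same bound holds for the indices with
$\langle z_v,y\rangle<-r$.
\end{proof}

Fix such samples. Interpolating around a sampled estimate of the weight is the
idea behind the probabilistic polynomials of Alman and Williams~\cite{AW15}. We
need a version that is correct as soon as one of two samples is accurate.

\begin{lemma}\label{lem:interpolate}
For $u,v\in\F_q$ and $\varphi\colon\mathbb Z\to\mathbb C$ with $|\varphi|\le1$
there is a polynomial $P_{u,v}[\varphi]$ on $\bits^b$, of degree at most $7r$
and absolute value at most $\Lambda$, such that
\[
 P_{u,v}[\varphi](y)=\varphi(|y|)\qquad
 \text{if }u\notin\List(y)\text{ or }v\notin\List(y).
\]
Conjugating $\varphi$ conjugates $P_{u,v}[\varphi]$. If $\varphi$ is
integer-valued, then the multilinear form of $P_{v,v}[\varphi]$ has integer
coefficients.
\end{lemma}

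\begin{proof}
An assignment $\sigma$ to $S_u\cup S_v$ determines $\est_u$ and $\est_v$. Let
$R_\sigma$ be the univariate polynomial that interpolates $\varphi$ at all
integers within distance $r$ of one of these two estimates. There are $d+1$
nodes, where $2r\le d\le4r+1$. Viewing $\sigma$ as a term, put
$P_{u,v}[\varphi](y)=\sum_\sigma\sigma(y)R_\sigma(|y|)$. This polynomial has
degree at most $6r+1$ and takes the required values.

The nodes are distinct integers within distance $2b$ of $|y|$, so Lagrange's
formula gives
\[
 |R_\sigma(|y|)|\le\sum_{j=0}^d\frac{(2b)^d}{j!\,(d-j)!}
 =\frac{(4b)^d}{d!}\le(2eh)^{5r}\le\Lambda .
\]
The claim about conjugation is immediate. If $u=v$, the nodes are consecutive,
so $R_\sigma$ is integer-valued on $\mathbb Z$ whenever $\varphi$ is. An
integer-valued function on the cube has integer multilinear coefficients.
\end{proof}

Membership in a list is witnessed by a non-negative polynomial of low degree.
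Put $Z_0=1$ and
\begin{equation}\label{eq:Z}
 Z_v(y)=\binom{|y|-\est_v(y)+r}{2r+1}^{2}\qquad(v\ne0),
\end{equation}
where the binomial coefficient is read as a polynomial in its upper argument.
Then $Z_v$ takes non-negative integer values, and $Z_v(y)\ne0$ if and only if
$v\in\List(y)$. Its degree is at most $7r$, and
$Z_v\le\bigl((2b)^{2r+1}/(2r+1)!\bigr)^2\le\Lambda$.

Finally, reweighting an open block by a non-negative polynomial of low degree
leaves its weight almost uniform modulo $p$.

\begin{lemma}\label{lem:hide}
Let $T$ be a term on $\bits^b$ with at least $\delta b$ unassigned variables,
and let $Q\ge0$ have degree at most $7rt$. Then
$\bigl|\E[TQ\,\omega^{a|y|}]\bigr|\le\eta\E[TQ]$ for every non-zero $a\in\F_p$.
\end{lemma}

\begin{proof}
Let $D=7rt$, and expand $Q$ in the Fourier basis of the subcube defined by $T$.
As $Q\ge0$, each coefficient is bounded in absolute value by the mean of $Q$ on
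this subcube. At most $(eb/D)^D\le h^D$ coefficients are non-zero. The
correlation of $\omega^{a|y|}$ with a parity of at most $D$ variables is a
product over the unassigned variables. Each variable outside the parity
contributes a factor of absolute value $|\cos(\pi a/p)|\le e^{-4/p^2}$, and
there are at least $\delta b/2$ such variables. Hence the ratio to be bounded
is at most
\[
 h^De^{-2\delta b/p^2}
 =\exp\bigl(21tb\ln p/p^3-2\delta b/p^2\bigr)\le\eta,
\]
by \eqref{eq:params}.
\end{proof}

\section{Expanding Systems}\label{sec:systems}

Let $N$ be large in terms of $\delta$, and put $M=p^{10}N$ and
$w=\lfloor\delta N/100\rfloor$. A \emph{system} consists of matrices
$A\in\F_p^{M\times N}$ and $B\in\F_q^{M\times N}$, vectors $\alpha\in\F_p^M$
and $\beta,s\in\F_q^M$, and a non-empty \emph{scope} $\Gamma(c)\subseteq[N]$ of
size at most $t$ for each $c\in[M]$. The rows $A_c$ and $B_c$ vanish outside
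$\Gamma(c)$. We write $\Gamma(U)=\bigcup_{c\in U}\Gamma(c)$.

\begin{definition}[The formula]\label{def:formula}
An assignment $x=(y_1,\dots,y_N)$ satisfies \emph{constraint} $c\in[M]$ if at
least one of the following holds:
\begin{enumerate}[label=(\alph*),nosep]
\item $A_c\cdot g(x)=\alpha_c$;
\item $\sum_{i\in\Gamma(c)}B_{ci}v_i=\beta_c$ for some choice of
$v_i\in\List(y_i)$;
\item $s_c\in\List(y_i)$ for some $i\in\Gamma(c)$.
\end{enumerate}
The formula $F$ has one clause for each constraint $c$ and each assignment to
the blocks in $\Gamma(c)$ that violates $c$. The clause excludes that
assignment.
\end{definition}

Thus $F$ is a $k$-CNF formula with at most $2^kM=O_\delta(N)$ clauses.

\begin{definition}[Expanding system]\label{def:expanding}
A system is \emph{expanding} if
\begin{enumerate}[label=(E\arabic*),nosep]
\item\label{E1} $|\Gamma(U)|>(1-\delta)N$ whenever $|U|\ge w$,
\item\label{E2} $|\Gamma(U)|>24|U|$ whenever $1\le|U|\le w$, and
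\item\label{E3} $|\Gamma(\supp\lambda)\setminus\supp(\lambda A)|\le24|\lambda|$
for all $\lambda\in\F_p^M$ with $|\lambda|\le3w$, and likewise for $B$ and all
$\kappa\in\F_q^M$ with $|\kappa|\le3w$.
\end{enumerate}
\end{definition}

The following theorem is proved in Section~\ref{sec:random}.

\begin{theorem}\label{thm:random}
For all large $N$ there is an expanding system whose formula is unsatisfiable.
\end{theorem}

Fix such a system. Since $72w\le\delta N$, Definition~\ref{def:expanding}
implies
\begin{align}
 w\le|\lambda|\le3w&\ \Longrightarrow\ |\lambda A|>(1-2\delta)N,
 \label{eq:medium}\\
 1\le|\lambda|\le w&\ \Longrightarrow\ \lambda A\ne0,\label{eq:short}
\end{align}
and the same statements hold for $\kappa$ and $B$.

The next lemma explains how we represent the characters of the second system.
It holds over any field with a primitive $q$th root of unity $\zeta$. A
\emph{proxy family} for a function $f$ on $\bits^b$ is a family
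$(H_v)_{v\in\F_q}$ of functions such that $H_v(y)=f(y)$ whenever
$v\notin\List(y)$. Given such a family, define
\begin{equation}\label{eq:twist}
 f^{(0)}=f,\qquad
 f^{(a)}=\frac1q\sum_{v\in\F_q}(1-\zeta^{av})H_v\quad(a\in\F_q,\ a\ne0).
\end{equation}
We denote the $c$th unit vector by $e_c$.

\begin{lemma}\label{lem:cancel}
Let $f_1,\dots,f_N$ be functions with proxy families, and for $\kappa\in\F_q^M$
let
\begin{equation}\label{eq:m}
 m_\kappa(x)=\zeta^{-\kappa\cdot\beta}\prod_{i=1}^Nf_i^{((\kappa B)_i)}(y_i).
\end{equation}
If $x$ violates constraint $c$, then $\sum_{z\in\F_q}m_{\kappa+ze_c}(x)=0$ for
every $\kappa$.
\end{lemma}

\begin{proof}
For a function $f$ with proxy family $(H_v)$, put $\sigma_v=(f-H_v)/q$ for
$v\ne0$, and put $\sigma_0=(f-H_0+\sum_uH_u)/q$. Then
$f^{(a)}=\sum_v\zeta^{av}\sigma_v$ for every $a$, including $a=0$. Moreover,
$\sigma_v(y)=0$ unless $v\in\List(y)$; here we use that $0$ is on every list.
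Applying this in each block,
\[
 m_\kappa(x)=\sum_{v\in\List(y_1)\times\dots\times\List(y_N)}
 \zeta^{\kappa\cdot(Bv-\beta)}\prod_i\sigma_{i,v_i}(y_i).
\]
Every $v$ in this sum has $B_c\cdot v\ne\beta_c$, because (b) fails. So summing
over the $c$th coordinate of $\kappa$ gives zero.
\end{proof}

\section{The Pseudo-Measure Vanishes on the Axioms}\label{sec:measure}

\subsection{Our Pseudo-Measure}

We work over $\mathbb C$, with $\zeta=e^{2\pi\mathrm i/q}$. For
$U\subseteq[M]$, let $d_i(U)$ be the number of $c\in U$ with $i\in\Gamma(c)$,
so that $\sum_id_i(U)\le t|U|$. The construction has three ingredients.

\paragraph{Characters.}
For $\lambda\in\F_p^M$ and $i\in[N]$, let
$f_{i,\lambda}(y)=\omega^{(\lambda A)_i|y|}$ and
\begin{equation}\label{eq:H}
 H_{i,\lambda,v}=\chi\cdot P_{v,v}\bigl[j\mapsto(-1)^j\bigr]\cdot
 \prod_{\substack{c\in\supp\lambda\\ i\in\Gamma(c)}}
 P_{v,s_c}\bigl[j\mapsto\omega^{\lambda_cA_{ci}j}\bigr].
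\end{equation}
By Lemma~\ref{lem:interpolate}, $(H_{i,\lambda,v})_v$ is a proxy family for
$f_{i,\lambda}$. Using \eqref{eq:twist}, define
\[
 m_{\lambda,\kappa}(x)=\omega^{-\lambda\cdot\alpha}\zeta^{-\kappa\cdot\beta}
 \prod_{i=1}^Nf_{i,\lambda}^{((\kappa B)_i)}(y_i).
\]
In particular, $m_{\lambda,0}=\omega^{\lambda\cdot(Ag-\alpha)}$. Writing
$d=d_i(\supp\lambda)$, we have
\begin{equation}\label{eq:factor}
 |f_{i,\lambda}^{(a)}|\le2\Lambda^{1+d}\ \text{ for all }a,
 \qquad
 \deg\bigl(\chi\cdot f_{i,\lambda}^{(a)}\bigr)\le7r(1+d)\ \text{ for }a\ne0.
\end{equation}

\paragraph{Coefficients.}
For integers $j,u\ge0$, let
$\gamma(j,u)=\sum_{\ell=0}^{2w-j}(-1)^\ell\binom u\ell$. Pascal's rule gives
\begin{equation}\label{eq:pascal}
 \gamma(j,u)=\gamma(j+1,u)+\gamma(j,u+1).
\end{equation}
Furthermore, $|\gamma(j,u)|\le2^u$ and
\begin{equation}\label{eq:gamma}
 \gamma(j,u)=
 \begin{cases}
 0&\text{if }j>2w,\\
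 1&\text{if }u=0\text{ and }j\le2w,\\
 0&\text{if }u\ge1\text{ and }j+u\le2w.
 \end{cases}
\end{equation}

\paragraph{Weights.}
With $Z_v$ as in \eqref{eq:Z}, let
\[
 \psi_c(x)=\sum_{i\in\Gamma(c)}Z_{s_c}(y_i)+
 \sum_{\substack{v\in\F_q^{\Gamma(c)}\\ B_c\cdot v=\beta_c}}\
 \prod_{i\in\Gamma(c)}Z_{v_i}(y_i),
 \qquad \psi_E=\prod_{c\in E}\psi_c .
\]
Then $\psi_c(x)\ge1$ if (b) or (c) of Definition~\ref{def:formula} holds, and
$\psi_c(x)=0$ otherwise. Also,
$\psi_c\le t\Lambda+q^t\Lambda^t\le\Lambda^{2t}$. Multiplying out, $\psi_E$ is
a sum of products
\begin{equation}\label{eq:Q}
 Q(x)=\prod_{i=1}^NQ_i(y_i),\qquad Q_i\ge0,\qquad\deg Q_i\le7r\,d_i(E).
\end{equation}
We call these products the \emph{components} of $\psi_E$.

\begin{definition}
A triple $(E,\lambda,\kappa)$ is \emph{admissible} if the sets $E$,
$\supp\lambda$ and $\supp\kappa$ are pairwise disjoint, $|E|\le w$, and
$|\lambda|+|\kappa|\le3w$. We define
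\begin{equation}\label{eq:mu}
 \mu=\sum_{(E,\lambda,\kappa)\text{ admissible}}
 \gamma(|\lambda|,|\kappa|)\,\psi_E\,m_{\lambda,\kappa}.
\end{equation}
\end{definition}

Negating $\lambda$ and $\kappa$ conjugates a summand, so $\mu$ is real. There
are at most $(2pq)^M$ triples. A summand with non-zero coefficient has
$|\lambda|\le2w$, and therefore
\begin{equation}\label{eq:sup}
 |\gamma(|\lambda|,|\kappa|)|\le2^N,\qquad\psi_E\le\Lambda^{2tw},\qquad
 \prod_i2\Lambda^{1+d_i(\supp\lambda)}\le2^N\Lambda^{N+2tw}.
\end{equation}
Hence $|\mu|\le K$, where $K=(2pq)^M4^N\Lambda^{N+4tw}$. As $N+4tw\le tN$ and
$b=p^{24}$, \eqref{eq:params} gives
\[
 \frac{\ln K}N\le p^{10}\ln(2pq)+2+\frac{18tb\ln p}{p^3}
 =o\Bigl(\frac{\delta^2b}{p^2}\Bigr).
\]
It follows that
\begin{equation}\label{eq:K}
 K\le2^{\delta n}\qquad\text{and}\qquad K^4\eta^{\delta N}\le1 .
\end{equation}
The first inequality proves \ref{M4}.

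\subsection{Only the Boundary Survives}

The following lemma implies \ref{M1}.

\begin{lemma}\label{lem:axioms}
Let $T$ be a term with $|T|\le(1-3\delta)n$, and suppose that some constraint
$c$ is violated by all assignments that extend $T$. Then $\E[\mu T]=0$.
\end{lemma}

\begin{proof}
Let $x$ violate $c$, and suppose $\lambda_c=\kappa_c=0$. Since (c) fails,
$s_c\notin\List(y_i)$ for all $i\in\Gamma(c)$. So when $\lambda$ is replaced by
$\lambda+ze_c$ with $z\ne0$, the new factor in \eqref{eq:H} equals
$\omega^{zA_{ci}|y_i|}$ at $y_i$, for every $v$. The function $f_{i,\lambda}$
changes by the same factor. Thus
\[
 m_{\lambda+ze_c,\kappa}(x)
 =\omega^{z(A_c\cdot g(x)-\alpha_c)}\,m_{\lambda,\kappa}(x).
\]
Since (a) fails, this gives the first of the identities
\[
 \sum_{z\in\F_p\setminus\{0\}}m_{\lambda+ze_c,\kappa}(x)
 =-m_{\lambda,\kappa}(x),\qquad
 \sum_{z\in\F_q\setminus\{0\}}m_{\lambda,\kappa+ze_c}(x)
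 =-m_{\lambda,\kappa}(x).
\]
The second one is Lemma~\ref{lem:cancel}.

The summands of \eqref{eq:mu} with $c\in E$ vanish at $x$, because
$\psi_c(x)=0$. Now take an admissible triple that does not involve $c$, and let
$j=|\lambda|$ and $u=|\kappa|$. If $j+u<3w$, group it with all triples obtained
by making exactly one of $\lambda_c$ and $\kappa_c$ non-zero. By
\eqref{eq:pascal}, the group contributes
\[
 \bigl(\gamma(j,u)-\gamma(j+1,u)-\gamma(j,u+1)\bigr)
 \psi_E(x)\,m_{\lambda,\kappa}(x)=0 .
\]
Every admissible triple with $c\in\supp\lambda\cup\supp\kappa$ lies in exactly
one group. Hence, on the subcube $T$, the function $\mu$ equals the part of
\eqref{eq:mu} formed by the triples that do not involve $c$ and satisfy
$|\lambda|+|\kappa|=3w$.

Consider such a triple with non-zero coefficient. Then $|\lambda|\le2w$, so
$w\le|\kappa|\le3w$. By \eqref{eq:medium}, the blocks in $Y=\supp(\kappa B)$
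contain more than $(1-2\delta)n$ variables. Fix the variables outside these
blocks arbitrarily. By \eqref{eq:factor} and \eqref{eq:Q}, the function
$T\psi_Em_{\lambda,\kappa}$ becomes the parity of all remaining variables times
a polynomial of degree at most
\[
 |T|+7rtw+7r(N+2tw)\le|T|+7rtN\le(1-2\delta)n .
\]
Its expectation is zero by \eqref{eq:parity}.
\end{proof}

\section{All Narrow Terms Are Non-Negative}\label{sec:positive}

In this section we prove \ref{M2} and \ref{M3}. We first split a narrow term
into pieces by means of a closure operation, a standard device for expanding
formulas (see, e.g.,~\cite{AR03}).

A constraint $c$ is \emph{inside} $I\subseteq[N]$ if $\Gamma(c)\subseteq I$. By
\ref{E1}, fewer than $w$ constraints are inside any set of at most
$(1-\delta)N$ blocks. The set $I$ is \emph{closed} if every
$\lambda\in\F_p^M$ with $|\lambda|\le w$ and $\supp(\lambda A)\subseteq I$ is
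supported on constraints inside $I$. By \eqref{eq:short}, the empty set is
closed.

\begin{lemma}\label{lem:closure}
Every set $I_0$ of at most $(1-5\delta)N$ blocks is contained in a closed set
of size at most $|I_0|+\delta N$.
\end{lemma}

\begin{proof}
Start with $I=I_0$. While $I$ is not closed, take a witness $\lambda$ and set
its coordinates at constraints inside $I$ to zero. The resulting vector is
non-zero and still satisfies $\supp(\lambda A)\subseteq I$. Mark the
constraints in its support and add their scopes to $I$. By \ref{E3}, this adds
at most $24$ blocks per newly marked constraint.

If $|I|\le(1-4\delta)N$ before a step, then fewer than $w$ constraints are
marked at that time, since all of them are inside $I$. After the step fewer
than $2w$ are marked, so $|I|\le|I_0|+48w\le|I_0|+\delta N\le(1-4\delta)N$.
This bound therefore holds until the process ends.
\end{proof}

\begin{definition}[Settled term]
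A term $T$ is \emph{settled} if there is a closed set $I$ with
$|I|\le(1-4\delta)N$ such that $T$ assigns all variables in the blocks of $I$,
$T$ satisfies all constraints inside $I$, and all other blocks are open in $T$.
\end{definition}

\begin{lemma}\label{lem:settled}
Every settled term $T$ satisfies $\E[\mu T]\ge2^{-|T|-N-1}$.
\end{lemma}

Let us first see that this suffices. A spread term is settled with
$I=\emptyset$, which gives \ref{M3}. For \ref{M2}, let $T$ be narrow and let
$I_0$ be the set of blocks that are not open. Of the at least $6\delta n$
unassigned variables, at most $\delta n$ lie in these blocks. Hence
$|I_0|\le(1-5\delta)N$. Let $I$ be the closed set from
Lemma~\ref{lem:closure}, and write $T$ as the sum of its extensions to all
variables in the blocks of $I$. Each extension leaves at least $4\delta n$
variables unassigned. If it violates a constraint inside $I$, it has measure
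zero by Lemma~\ref{lem:axioms}. Otherwise it is settled and has positive
measure.

It remains to prove Lemma~\ref{lem:settled}. Fix a settled term
$T=\prod_iT_i(y_i)$ with closed set $I$. By \eqref{eq:gamma}, the summands of
\eqref{eq:mu} with $\kappa=0$ add up to the \emph{main part}
\[
 \mu_0=\sum_{|E|\le w}\psi_E\,\nu_E(g),\qquad
 \nu_E(g)=\sum_{\substack{|\lambda|\le2w\\ E\cap\supp\lambda=\emptyset}}
 \omega^{\lambda\cdot(Ag-\alpha)} .
\]
Call a block $i$ \emph{heavy for $U$} if $d_i(U)\ge t$. At most $|U|$ blocks
are heavy for $U$.

\subsection{The Correction Is Small}

\begin{lemma}\label{lem:correction}
$\bigl|\E[(\mu-\mu_0)T]\bigr|\le K\eta^{\delta N}2^{-|T|}$.
\end{lemma}

\begin{proof}
Take an admissible triple with $\kappa\ne0$ and non-zero coefficient, and let
$Q$ be a component of $\psi_E$. By \eqref{eq:gamma} we have
$|\lambda|\le2w<|\lambda|+|\kappa|\le3w$, so $|\lambda|$ or $|\kappa|$ lies in
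$[w,3w]$. By \eqref{eq:medium}, the set $\supp(\lambda A)\cup\supp(\kappa B)$
has more than $(1-2\delta)N$ elements. Discard the blocks in $I$ and the at
most $3w\le\delta N$ blocks that are heavy for $E\cup\supp\lambda$. At least
$\delta N$ blocks remain, and all of them are open.

Up to a root of unity, $\E[TQm_{\lambda,\kappa}]$ is the product over all
blocks of $\E[T_iQ_if_{i,\lambda}^{((\kappa B)_i)}]$. Consider a remaining
block $i$. If $(\kappa B)_i\ne0$, then by \eqref{eq:factor} and \eqref{eq:Q}
the integrand is $\chi$ times a polynomial of degree at most
$(1-\delta)b+7rt<b$, so the factor is zero. Otherwise $(\lambda A)_i\ne0$, and
Lemma~\ref{lem:hide} bounds the factor by $\eta\E[T_iQ_i]$. In all other blocks
we use the pointwise bound in \eqref{eq:factor}. Together with \eqref{eq:sup},
this yields
\[
 \bigl|\E[TQm_{\lambda,\kappa}]\bigr|
 \le\eta^{\delta N}\,2^N\Lambda^{N+2tw}\,\E[TQ].
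\]
The sum of $\E[TQ]$ over all components is
$\E[T\psi_E]\le\Lambda^{2tw}2^{-|T|}$. Multiplying by the bound $2^N$ on the
coefficient and summing over the triples proves the lemma.
\end{proof}

\subsection{The Main Part Is Positive}

\begin{lemma}\label{lem:mainpart}
$\E[\mu_0T]\ge\bigl(2^{-N}-K^2\eta^{\delta N}\bigr)2^{-|T|}$.
\end{lemma}

\begin{proof}
Fix $E$ with $|E|\le w$ and a component $Q$ of $\psi_E$ with $\E[TQ]>0$. Sample
$x$ with probability proportional to $T(x)Q(x)$, and let $\E'$ denote
expectation under this distribution. The coordinates of $g=g(x)$ are
independent. Let $I_E$ consist of $I$ and the blocks that are heavy for $E$, so
that $|I_E|\le(1-3\delta)N$. For $i\notin I_E$, Lemma~\ref{lem:hide} and
Fourier inversion show that $g_i$ takes each value with probability at least
$(1-p\eta)/p$.

We may therefore generate $g$ as follows. Put each $i\notin I_E$ into a set $R$
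independently with probability $p\eta$. Sample the coordinates in
$J=I_E\cup R$ independently from suitable distributions, and sample all other
coordinates uniformly. Conditioned on $R$ and on the coordinates in $J$, the
expectation of $\nu_E(g)$ is
\begin{equation}\label{eq:subgroup}
 \sum_{\lambda\in G}\omega^{\lambda\cdot(Ag-\alpha)},\qquad
 G=\bigl\{\lambda:|\lambda|\le2w,\ E\cap\supp\lambda=\emptyset,\
 \supp(\lambda A)\subseteq J\bigr\}.
\end{equation}

Suppose $|R|\le\delta N$. Then $|J|\le(1-2\delta)N$, so by \eqref{eq:medium}
every $\lambda\in G$ has $|\lambda|<w$. Thus $G$ is closed under addition. The
sum in \eqref{eq:subgroup} is then the sum of a character over a group, and it
equals $0$ or $|G|$. The event $|R|>\delta N$ has probability at most
$2^N(p\eta)^{\delta N}$, and $|\nu_E|\le p^M$ always holds. Hence
\begin{equation}\label{eq:general}
 \E'[\nu_E]\ge-(2p)^Np^M\eta^{\delta N}\ge-K\eta^{\delta N}.
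\end{equation}

Now let $E^*$ be the set of constraints inside $I$ for which (a) fails under
$T$. Then $|E^*|<w$ and $I_{E^*}=I$. Since $T$ satisfies these constraints,
$\psi_{E^*}\ge1$ on the subcube $T$. With probability at least
$(1-p\eta)^N\ge2^{-N}$ we have $R=\emptyset$, and hence $J=I$. As $I$ is
closed, every $\lambda\in G$ is then supported on constraints that are inside
$I$ and not in $E^*$. All of these satisfy (a), so \eqref{eq:subgroup} equals
$|G|\ge1$. For $E=E^*$ we may thus improve \eqref{eq:general} to
$\E'[\nu_{E^*}]\ge2^{-N}-K\eta^{\delta N}$.

Multiplying by $\E[TQ]$ and summing over $E$ and $Q$, we obtain
\[
 \E[\mu_0T]\ge2^{-N}\E[T\psi_{E^*}]-K\eta^{\delta N}\sum_{|E|\le w}\E[T\psi_E].
\]
Here $\E[T\psi_{E^*}]\ge2^{-|T|}$, and the last sum is at most
$2^M\Lambda^{2tw}2^{-|T|}\le K2^{-|T|}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:settled}]
By \eqref{eq:K} and $K\ge4^N$, we have
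$(K+K^2)\eta^{\delta N}\le2K^{-2}\le2^{-N-1}$. Now combine
Lemmas~\ref{lem:correction} and~\ref{lem:mainpart}.
\end{proof}

This completes the proof that $\mu$ is a pseudo-measure.

\section{Designs Exist over Every Field}\label{sec:ns}

Designs need not be non-negative, and the second system of equations is enough
to construct them.

\begin{lemma}\label{lem:design}
Every spread term $\rho$ has a design over $\F$.
\end{lemma}

\begin{proof}
Since $q$ is not the characteristic of $\F$, we can adjoin a primitive $q$th
root of unity $\zeta$. Let $n_i$ be the number of variables in block $i$ that
$\rho$ sets to $1$, and let $f_i(y)$ be the indicator of $|y|=n_i$. Let
$\varphi_i\colon\mathbb Z\to\mathbb Z$ equal $(-1)^{n_i}$ at $n_i$ and $0$
elsewhere. The polynomials $P_{v,v}[\varphi_i]$ have integer coefficients, so
they can be read over $\F$, and the functions $\chi\cdot P_{v,v}[\varphi_i]$
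form a proxy family for $f_i$. In particular, for $a\ne0$ the function
$f_i^{(a)}$ is $\chi$ times a polynomial of degree at most $7r$. With
$m_\kappa$ as in \eqref{eq:m}, define
\[
 \mathcal D(P)=\sum_{|\kappa|\le w}\ \sum_{x\in\bits^n}m_\kappa(x)P(x).
\]

Let $T$ be a narrow term that falsifies a clause of constraint $c$. By
Lemma~\ref{lem:cancel}, all summands of $\mathcal D(T)$ cancel except those
with $|\kappa|=w$ and $\kappa_c=0$. For such a $\kappa$, the blocks in
$\supp(\kappa B)$ contain more than $(1-2\delta)n$ variables, by
\eqref{eq:medium}. As a function of these variables, $m_\kappa T$ is their
parity times a polynomial of degree at most $|T|+7rN\le(1-2\delta)n$. So
$\mathcal D(T)=0$ by \eqref{eq:parity}.

Exactly one extension of $\rho$ has weight $n_i$ in every block $i$, so
$\kappa=0$ contributes $1$ to $\mathcal D(\rho)$. For every other $\kappa$,
\eqref{eq:short} provides a block $i$ with $(\kappa B)_i\ne0$. The sum over
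this block vanishes by \eqref{eq:parity}, because $(1-\delta)b+7r<b$. Hence
$\mathcal D(\rho)=1$.
\end{proof}

\section{Random Systems Are Expanding and Unsatisfiable}\label{sec:random}

Only Theorem~\ref{thm:random} remains in the proof of
Theorem~\ref{thm:measure}.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Give each constraint $t$ \emph{slots}. Each slot independently receives a
uniform block, a uniform non-zero coefficient in $\F_p$ and a uniform non-zero
coefficient in $\F_q$. Let $\Gamma(c)$ be the set of blocks in the slots of
$c$, and let $A_{ci}$ and $B_{ci}$ be the sums of the respective coefficients
over the slots of $c$ with block $i$. Choose $\alpha$, $\beta$ and $s$
uniformly and independently. We show that each required property fails with
probability $o(1)$ as $\delta\to0$, for $N$ large in terms of $\delta$.

\emph{Property \ref{E1}.} If it fails, the slots of some $w$ constraints all
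lie in a set of at most $(1-\delta)N$ blocks. As $N\le200w/\delta$, this has
probability at most
\[
 \binom Mw2^N(1-\delta)^{tw}
 \le\exp\Bigl(w\bigl(\ln(200ep^{10}/\delta)+200/\delta-\delta^{-2}\bigr)\Bigr)
 =o(1).
\]

\emph{Property \ref{E2}.} Let $1\le u\le w$ and $z=24u/N\le\delta$. The
probability that some $u$ constraints cover at most $24u$ blocks is at most
\[
 \binom Mu\binom N{24u}z^{tu}
 \le\bigl(24e^{25}p^{10}z^{t-25}\bigr)^u
 \le\bigl(24e^{25}p^{10}\delta^{t-25}\bigr)^u .
\]
These bounds sum to $o(1)$.

\emph{Property \ref{E3}.} Fix $\lambda$ with $|\lambda|=u\in[1,3w]$, and reveal
the $tu$ slots of its constraints one at a time. Call a slot \emph{cancelling}
if its block $i$ occurred in an earlier slot and it brings the running value of
$(\lambda A)_i$ to zero. Given the past, a slot is cancelling with probability
at most $\frac{tu}N\cdot\frac1{p-1}\le\frac{2tu}{pN}$. For every block in
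$\Gamma(\supp\lambda)\setminus\supp(\lambda A)$, the last slot with that block
is cancelling. A union bound over $\lambda$ and over sets of $24u$ slots bounds
the failure probability at weight $u$ by
\[
 \binom Mup^u\binom{tu}{24u}\Bigl(\frac{2tu}{pN}\Bigr)^{24u}
 \le\Bigl(\frac{ep^{11}N}u\Bigr)^u\Bigl(\frac{t^2u}{pN}\Bigr)^{24u}
 \le\Bigl(\frac ep\Bigr)^u,
\]
where we used $u\le N$ and $t^2\le\sqrt p$. These bounds sum to $o(1)$. The
same calculation applies to $B$, since $M\le q^{10}N$ and $t^2\le\sqrt q$.

\emph{Unsatisfiability.} Fix the scopes and the matrices. Whether $x$ satisfies
a constraint depends only on $g(x)$ and the $N$ lists. By
Lemma~\ref{lem:lists}, this data takes at most $(pq^L)^N$ values. For each
value, the constraints are satisfied independently over the choice of $\alpha$,
$\beta$ and $s$, each with probability at most $1/p+L^t/q+tL/q\le1/2$. So $F$
is satisfiable with probability at most $(pq^L)^N2^{-M}$. This is $o(1)$,
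because $\ln(pq^L)=O(p^9t\ln p)=o(p^{10})$.
\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

We have shown that, as $k$ grows, the worst-case degree and the logarithm of
the worst-case size of Sherali-Adams and Nullstellensatz refutations of $k$-CNF
formulas are both $(1-o(1))n$. The main remaining question is whether the base
$3/2$ can be improved when twin variables and arbitrary coefficients are
allowed together. Any improvement for Sherali-Adams would carry over to general
resolution.

Our argument does not cover polynomial calculus or Sum-of-Squares. For the
latter, one would have to control the reweighting of a block by squares of much
higher degree than Lemma~\ref{lem:hide} permits, and we expect that this
requires a different encoding of residues.

Finally, we obtain $\eps=k^{-c}$ for a small constant $c>0$ that we have not
optimized. It would be interesting to determine the right dependence on $k$,
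and to find explicit formulas for which the same bounds hold.

\end{document}
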